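# Gaussian approximation at the rate $n^{-1/2}$ for high-dimensional dependent data, without covariance restrictions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that sums of dependent random vectors in $\mathbb R^p$ are approximately Gaussian over rectangles at the rate $n^{-1/2}$, up to powers of $\log(np)$. The result covers exponentially $\alpha$-mixing sequences, dependency graphs, and physically dependent time series with exponential decay. Stationarity is not required, and the covariance matrix may be singular. The exponent $1/2$ is optimal. The previously known exponents in this generality were $1/9$ for mixing sequences and at most $1/6$ in the other two settings.

## 1. Introduction

Let $W$ be a centered random vector in $\mathbb R^p$ with covariance $\Sigma$, and let $Z\sim N(0,\Sigma)$. Put
$$\rho(W)=\sup_{A}|P(W\in A)-P(Z\in A)|,$$
where $A$ ranges over axis-parallel rectangles. We ask how fast $\rho(W)$ decays for a normalized sum of $n$ weakly dependent vectors, if the only assumption on $\Sigma$ is a lower bound on its diagonal.

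### Previous results

Rates in this subsection omit logarithmic factors and assume sub-exponential coordinates.

For independent summands, the theory begun in [5] reached $n^{-1/4}$ in [7] and $n^{-1/3}$ in [13]. The optimal rate $n^{-1/2}$ was obtained recently by Chernozhukov, Chetverikov, Kato and Koike [8] and, for i.i.d. sub-Gaussian data, by Lopes and Masini [15].

For dependent summands, the best general bounds I know are those of Chang, Chen and Wu [4], which followed work of Zhang and Wu [20] and Zhang and Cheng [21].

| Dependence | Chang–Chen–Wu | This paper |
|---|---|---|
| $\alpha$-mixing, (stretched) exponential decay | $n^{-1/9}$ | $n^{-1/2}$ |
| $m$-dependence, bounded-degree dependency graph | $n^{-1/6}$ | $n^{-1/2}$ |
| Physical dependence, exponential decay | $n^{-1/6+o(1)}$ | $n^{-1/2}$ |
| Physical dependence, decay $k^{-a}$ | $n^{-a/\min(3+9a,\,12+6a)}$ | $n^{-a/(2a+1)}$ |

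Fast rates under dependence have required restrictions on the covariance. Bong, Kuchibhotla and Rinaldo [2] treat $m$-dependent sequences with nondegenerate covariances. Su and Sun [17] treat martingales under a summability condition on the rows of $\Sigma$. Inserting [8] into the usual blocking argument, with blocks of length $k$, gives only $\sqrt{k/n}+k^{-1/2}\ge n^{-1/4}$.

### New results

A graph on $[n]$ is a *dependency graph* for $(X_i)$ if the subfamilies indexed by any two disjoint sets with no edge between them are independent. The mixing coefficient $\alpha(k)$ is the supremum of $|P(A\cap B)-P(A)P(B)|$ over $t$, $A\in\sigma(X_i:i\le t)$ and $B\in\sigma(X_i:i\ge t+k)$.

Write $L=\log(3np)$. Constants $c,C,C_0,\dots$ are absolute unless stated otherwise. For vectors and tensors, $|\cdot|_1$ and $|\cdot|_\infty$ are the entrywise norms.

**Theorem 1.** Let $X_1,\dots,X_n\in\mathbb R^p$ be centered, with $|X_i|_\infty\le\delta$. Let $W=\sum_iX_i$, and assume $\operatorname{Var}W_j\ge1$ for all $j$.

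(a) If $(X_i)$ has a dependency graph with all degrees less than $D$, then $\rho(W)\le CD\delta L^{24}$.

(b) If $\alpha(m)\le e^{-C_0L^2}$ for some integer $m\ge1$, then $\rho(W)\le Cm\delta L^{25}$.

Both bounds are sharp up to the logarithms. To see this, take $p=1$ and $N$ independent signs, each repeated $D=m$ times. After normalization $D\delta=N^{-1/2}$, and $W$ has an atom of mass at least $cN^{-1/2}$.

For a time series $\xi_i=g_i(U_i,U_{i-1},\dots)$ with i.i.d. $U_i$, define Wu's physical dependence measure [19] as follows. Let $\theta_q(k)$ be the maximum over $i,j$ of the $L^q$ norm of the change in $\xi_{ij}$ when $U_{i-k}$ is resampled. Put $\Theta_q(k)=\sum_{l\ge k}\theta_q(l)$.

**Corollary 2.** Let $W=n^{-1/2}\sum_i\xi_i$, where the $\xi_i$ are centered and $\operatorname{Var}W_j\ge1$ for all $j$. Let $B\ge1$. In (i)–(iii), assume $E e^{|\xi_{ij}|/B}\le2$ for all $i,j$.

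(i) If there is a dependency graph with degrees less than $D$, then $\rho(W)\le CBDL^{25}n^{-1/2}$.

(ii) If $\alpha(k)\le K_0e^{-k^\gamma/K_0}$ for all $k$, then $\rho(W)\le CBL^{26+2/\gamma}n^{-1/2}$.

(iii) If $\Theta_2(k)\le BK_0e^{-k^\gamma/K_0}$ for all $k$, then $\rho(W)\le CBL^{25+1/\gamma}n^{-1/2}$.

(iv) If $\Theta_q(k)\le Bq^\nu(k+1)^{-a}$ for all $q\ge2$ and $k\ge0$, then $\rho(W)\le CBL^{25+\nu}n^{-a/(2a+1)}$.

Here $C$ may depend on the positive constants $K_0,\gamma,a,\nu$.

The bounds are linear in $B$, so they also cover sparse sums. For kernel estimators with bandwidth $h$, evaluated on a grid, $B\asymp h^{-1/2}$, and (i)–(iii) give the rate $(nh)^{-1/2}$.

The powers of $L$ are not optimized, so earlier bounds can be better when $\log p$ grows like a power of $n$. I do not claim that the exponent in (iv) is optimal.

### The idea

The proof for independent summands in [8] uses the identity $\sum_i\operatorname{Var}(u\cdot X_i)=\operatorname{Var}(u\cdot W)$ in every direction $u$. Under dependence, the right side can be smaller than the left by a factor of order $n$, even if no coordinate is degenerate. This happens when $u\cdot X_i$ telescopes. The sum then has far more terms than its variance accounts for.

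Dette and Wu [9] met such a mismatch for kernel sums, where most summands of each coordinate vanish. They rewrite each coordinate separately, deleting its zero entries, so that the number of summands matches the variance.

We similarly regroup every linear combination $u\cdot W$, merging the stretches over which its variance does not accumulate (Lemma 6). This bounds its cumulants in terms of its own variance. For general graphs, a complex-analytic argument gives the same kind of bound.

Different directions need different regroupings, and these cannot be realigned into one sequence of vectors as in [9]. The main new tool, Proposition 4, removes the need to realign them. It writes the derivatives of any Gaussian orthant probability as well-controlled mixtures of products of *sparse* vectors. Cumulant bounds in one direction at a time are therefore enough.

### Standard facts

Throughout, $G$ is a standard Gaussian vector, independent of everything else. We use the following facts.

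* **Nazarov's inequality** [6]. If $Y$ is centered Gaussian with coordinate variances at least $h^2$, then $P(Y\le b+a\mathbf 1)-P(Y\le b)\le C(a/h)\sqrt{\log(ep)}$ for $a>0$.
* **Log-concavity** [3]. Gaussian distribution functions and marginals of log-concave laws are log-concave. A real log-concave variable satisfies $E|\zeta|\ge c(E\zeta^2)^{1/2}$.
* **Covariance inequality.** Two variables bounded by $1$, measurable with respect to a past and a future at distance $k$, have covariance at most $4\alpha(k)$ in absolute value.
* **Polarization.** For a symmetric $r$-tensor $T$, the quantity $|\langle T,u_1\otimes\dots\otimes u_r\rangle|$ is at most $e^r$ times the maximum of $|\langle T,u^{\otimes r}\rangle|$ over the convex hull of the $\pm u_i$.

## 2. Derivatives of Gaussian orthant probabilities

Let $S$ be a positive definite $p\times p$ matrix. Put $v_i=S^{1/2}e_i$, $Y_i=v_i\cdot G$ and $F(b)=P(Y\le b)$. For $K\subset[p]$, write
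$$F_K=\Big(\prod_{i\in K}\partial_i\Big)F,\qquad d_K=(\det S_{KK})^{1/2}.$$
Define the mass of the face $K$ by
$$\pi_K=(2\pi)^{|K|/2}d_KF_K(b)=e^{-b_K^\top S_{KK}^{-1}b_K/2}\,P(Y\le b\mid Y_K=b_K)\in(0,1].$$
Let $\mu_K$ be the law of $G$ given $Y_K=b_K$ and $Y\le b$, and let $\bar x_K$ be its mean.

Translating the Gaussian density gives
$$F_K(b+S^{1/2}w)=F_K(b)\int e^{-w\cdot x-w\cdot w/2}\,d\mu_K(x),$$
which extends to an entire function of $w$. Since $\pi_K\le1$ also at the translated point, for real $w$ we have $\int e^{-w\cdot x}d\mu_K\le e^{|w|^2/2}/\pi_K$. Jensen's inequality with $w=-\bar x_K$ yields
$$|\bar x_K|^2\le2\log(1/\pi_K).\tag{1}$$

Fix $\ell\ge\log(ep)$ and put $H=\ell^{3/2}$. If $w$ is real and $|w|\le\ell^{-1/2}$, then
$$\int e^{-w\cdot x}d\mu_K\le\Big(\int e^{-\ell w\cdot x}d\mu_K\Big)^{1/\ell}\le e^{1/2}\pi_K^{-1/\ell}.$$
Write $\nabla_w=\sum_i(v_i\cdot w)\partial_i$. Let $w_1,\dots,w_l$ be unit vectors, with $l\le\ell$. Cauchy's estimate, applied at $w=\sum_a z_aw_a$ on the polydisc $|z_a|\le1/H$, gives
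$$|\nabla_{w_1}\cdots\nabla_{w_l}F_K(b)|\le eH^l\pi_K^{-1/\ell}F_K(b).\tag{2}$$

The next lemma says that a polytope has small Gaussian surface area *relative to its measure*, once a few of its normals are projected out.

**Lemma 3.** If $F(b)\ge e^{-\ell}$, there is $J\subset[p]$ with $|J|\le8\ell$ such that
$$\sum_i\operatorname{dist}\big(v_i,\operatorname{span}\{v_j:j\in J\}\big)\,\partial_iF(b)\le C\ell^{5/2}F(b).$$

*Proof.* By rescaling, assume $|v_i|=1$. Put
$$a_i=\partial_i\log F(b)>0,\quad T=\max\Big(\ell,\sum_i a_ib_i\Big),\quad \tau=\sqrt{\ell/T},\quad N(x)=\sum_i a_i|v_i\cdot x|.$$

*Step 1: a small-ball estimate.* Let $G'$ be an independent copy of $G$. The vectors $(G\pm\tau G')/\sqrt{1+\tau^2}$ are standard Gaussian. Their correlation is nonnegative because $\tau\le1$, so they can be realized as conditionally i.i.d. vectors. Hence both lie in $\{x:v_i\cdot x\le b_i\ \forall i\}$ with probability at least $F(b)^2$.

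This event says that $v_i\cdot G\le b_i':=\sqrt{1+\tau^2}\,b_i-\tau|v_i\cdot G'|$ for all $i$. By log-concavity, $F(b')\le F(b)\exp\sum_i a_i(b_i'-b_i)$. Therefore
$$F(b)^2\le F(b)\,e^{\tau^2T/2}\,Ee^{-\tau N(G')},\qquad\text{and so}\qquad Ee^{-\tau N(G')}\ge e^{-2\ell}.$$

*Step 2: an exceptional subspace.* Let $\nu$ have density proportional to $e^{-\tau N}$ with respect to the standard Gaussian measure $\gamma$. It is symmetric and log-concave, and
$$\mathrm{KL}(\nu\|\gamma)+\tau\int N\,d\nu=-\log Ee^{-\tau N(G')}\le2\ell.$$
Let $\lambda_k$ be the eigenvalues of its covariance. Gaussians maximize entropy for a given covariance, so
$$\mathrm{KL}(\nu\|\gamma)\ge\tfrac12\sum_k(\lambda_k-1-\log\lambda_k).$$
Each $\lambda_k<1/4$ contributes more than $1/4$. The corresponding eigenvectors thus span a space $U$ with $\dim U\le8\ell$.

Let $Q$ be the orthogonal projection onto $U^\perp$. By log-concavity, $\int|v_i\cdot x|\,d\nu\ge c|Qv_i|$. It follows that
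$$\sigma:=\sum_i a_i|Qv_i|\le C\ell/\tau=C\sqrt{\ell T}.\tag{3}$$

*Step 3: bounding $T$.* Apply the divergence theorem on the polytope to $(I-Q)x$ times the Gaussian density. The divergence equals $\dim U-|(I-Q)x|^2$ times the density, so
$$\sum_i a_i\,v_i\cdot(I-Q)\bar x_{\{i\}}\le\dim U.$$
Since $v_i\cdot\bar x_{\{i\}}=b_i$, we get
$$\sum_i a_ib_i\le8\ell+\sum_i a_i|Qv_i|\,|\bar x_{\{i\}}|.$$
We have $\pi_{\{i\}}\ge a_ie^{-\ell}$, so (1) gives $|\bar x_{\{i\}}|^2\le2\ell+2\log(1/a_i)$. Thus $|\bar x_{\{i\}}|\le2\sqrt\ell$ if $a_i\ge1/p$, and $a_i|\bar x_{\{i\}}|\le2\sqrt\ell/p$ otherwise. By (3),
$$T\le8\ell+2\sqrt\ell(\sigma+1)\le C\ell\sqrt T.$$
Hence $T\le C\ell^2$ and $\sigma\le C\ell^{3/2}$.

*Step 4: choosing $J$.* Put $\omega_i=|Qv_i|+1/\sum_k a_k$. The vectors $z_i=(I-Q)v_i/\omega_i$ span $U$. Choose among them a basis $(z_j)_{j\in J}$ of maximal volume. By Cramer's rule, $z_i=\sum_{j\in J}c_{ij}z_j$ with $|c_{ij}|\le1$.

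The vector $v_i/\omega_i-\sum_{j\in J}c_{ij}v_j/\omega_j$ is then fixed by $Q$, so its length is at most $1+|J|$. The sum in the lemma is therefore at most $(1+8\ell)(\sigma+1)F(b)$. ∎

Call $u\in\mathbb R^p$ an *atom* if it has at most $10\ell$ nonzero coordinates and $u^\top Su\le1$. For an $r$-tensor $T$, let $\|T\|_*$ be the infimum of $\sum_a|t_a|$ over all representations
$$T=\sum_at_a\,u_{a1}\otimes\dots\otimes u_{ar}$$
by atoms. For $r=0$ this is the absolute value. Put $\chi=\max_iS_{ii}/\lambda_{\min}(S)$.

**Proposition 4.** Let $\Lambda=C_1\ell^{5/2}$ with $C_1$ large enough, and let $\Gamma=2pH\sqrt\chi$. For all $b$, all $j$ and all $r\le\ell$,
$$\|\nabla^r\partial_jF(b)\|_*\le e^2\big(\Lambda^r\,\partial_jF(b)+\Gamma^re^{-\ell}S_{jj}^{-1/2}\big).$$

*Proof.* We show by induction on $k$ that
$$\|\nabla^k\nabla_{w_1}\cdots\nabla_{w_l}F_K(b)\|_*\le e^2H^l\big(\Lambda^kF_K(b)+\Gamma^ke^{-\ell}/d_K\big)\tag{4}$$
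whenever the $w_a$ are unit vectors, $k+l\le\ell$ and $k+|K|\le\ell+1$. The proposition is the case $l=0$, $K=\{j\}$.

Suppose first that $\pi_K<e^{-\ell}$. Expand each gradient as $\sum_i e_i\partial_i$. Here $e_i/\sqrt{S_{ii}}$ is an atom, and $\partial_i=\nabla_w$ for some $w$ with $|w|\le\lambda_{\min}(S)^{-1/2}$. By (2), the left side of (4) is at most
$$eH^l(pH\sqrt\chi)^k\pi_K^{1-1/\ell}/d_K.$$
This proves (4) in this case.

Now suppose $\pi_K\ge e^{-\ell}$. For $k=0$, (4) follows from (2). For $k\ge1$, apply Lemma 3 to the conditional law of $Y_{K^c}$ given $Y_K=b_K$. Its orthant probability is at least $\pi_K$, and its normals are the projections of the $v_i$ orthogonally to $\operatorname{span}\{v_j:j\in K\}$.

Adding $K$ to the resulting index set gives $J\supset K$ with $|J|\le9\ell$ and
$$\sum_{i\notin J}r_iF_{K\cup\{i\}}(b)\le C\ell^{5/2}F_K(b),\qquad r_i:=\operatorname{dist}\big(v_i,\operatorname{span}\{v_j:j\in J\}\big)\le\frac{d_{K\cup\{i\}}}{d_K}.$$
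If $K=[p]$, simply take $J=K$.

Let $(w_a')$ be an orthonormal basis of this span. Put
$$u_a=S^{-1/2}w_a',\qquad e_i^\perp=e_i-\sum_a(v_i\cdot w_a')u_a.$$
The $u_a$ are supported on $J$, and $e_i^\perp=0$ for $i\in J$. The vectors $u_a$ and $e_i^\perp/r_i$, for $i\notin J$, are atoms. Moreover, as constant-coefficient operators,
$$\nabla=\sum_au_a\nabla_{w_a'}+\sum_{i\notin J}e_i^\perp\partial_i.$$
Apply this identity to one of the $k$ gradients and use the induction hypothesis. The left side of (4) is at most
$$e^2H^l\Big[(9\ell H+C\ell^{5/2})\Lambda^{k-1}F_K(b)+(pH+p)\Gamma^{k-1}e^{-\ell}/d_K\Big].$$
This proves (4). ∎

## 3. From one-dimensional cumulants to rectangles

Let $R=\lceil3L\rceil$ and $M_r(f)=\sup_x|\nabla^rf(x)|_1$. Let $c_r$ be the $r$-th cumulant tensor of $W$ divided by $(r-1)!$. In particular, $c_2=\Sigma$.

**Theorem 5.** Let $L\ge\log(ep)$ and $\varepsilon\ge e^{-L}$. Let $W$ be bounded and centered, with $\Sigma_{jj}=1$ for all $j$. Assume the following two conditions.

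**(A)** For every smooth $f$ with bounded derivatives,
$$\Big|E[W\cdot\nabla f(W)]-\sum_{r=2}^R\langle c_r,E\nabla^rf(W)\rangle\Big|\le e^{-5L}\max_{1\le r\le2R}\varepsilon^rM_r(f).$$

**(B)** For every $u\in\mathbb R^p$ and $3\le r\le R$,
$$|\langle c_r,u^{\otimes r}\rangle|\le(\varepsilon|u|_1)^{r-2}\big(u^\top\Sigma u+\varepsilon^2|u|_1^2\big).$$

Then $\rho_0:=\sup_b|P(W\le b)-P(Z\le b)|\le C\varepsilon L^{23}$.

*Proof.* Put $s_0=C_2\varepsilon L^{22}$, where $C_2$ is large. Until the last step, the constants $C$ do not depend on $C_2$. We may assume $s_0\le1$.

For $s\ge s_0$ and $t\in[0,1]$, apply Section 2 with $S=t\Sigma+s^2I$. Write
$$q_j=\partial_jF,\qquad \psi_j(t)=Eq_j(b-\sqrt{1-t}\,W),$$
$$\mathcal E_s(b)=P(W+sG\le b)-P(Z+sG\le b).$$
Then $\partial_j\mathcal E_s(b)=\psi_j(0)-\psi_j(1)$.

*Step 1: the size of $\sum_j\psi_j$.* We claim that
$$\sum_j\psi_j(t)\le CL^{3/2}(1+\rho_0/s_0).\tag{5}$$
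Let $h=\sqrt{t+s^2}$. Nazarov's inequality gives $\sum_jq_j\le C\sqrt L/h$ everywhere. This proves (5) for $t\ge1/2$.

For a threshold $y$, put $y_*=\min_iy_i$. Every point of every facet of $\{x:v_i\cdot x\le y_i\ \forall i\}$ has length at least $|y_*|/h$. By (1),
$$q_j(y)\le h^{-1}e^{-y_*^2/(2h^2)}.$$
Thus $\sum_jq_j(y)\le1$ unless $|y_*|<4h\sqrt L$.

For $y=b-\sqrt{1-t}\,W$ and $t\le1/2$, this exceptional event is contained in the difference of two nested orthants. By Nazarov's inequality, its probability is at most $ChL+2\rho_0$. This proves (5).

*Step 2: differentiating in $t$.* We have $\chi\le2e^{2L}$. Choose $\ell=CL^2$ so large that $2R\le\ell$ and $\Gamma^{2R}e^{-\ell}\le e^{-5L}$. Proposition 4 gives
$$\|\nabla^rq_j\|_*\le(CL^5)^r(q_j+e^{-5L}/s),\qquad1\le r\le2R.\tag{6}$$

An atom satisfies $|u|_1\le\sqrt{10\ell}/s\le CL/s$ and $tu^\top\Sigma u\le1$. Also $u^\top\Sigma u\le|u|_1^2$ and $\varepsilon\le\min(s,1)$. Hence
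$$u^\top\Sigma u+\varepsilon^2|u|_1^2\le CL^2/(t+s^2).$$
These bounds persist on the convex hull of the atoms. Condition (B), polarization and (6) give a geometric series with ratio $CL^6\varepsilon/s\le1/2$. Summing it,
$$\sum_{r=3}^R|\langle c_r,\nabla^rq_j\rangle|\le\frac{CL^{18}\varepsilon}{s(t+s^2)}\,(q_j+e^{-5L}/s).\tag{7}$$

Let $f(x)=q_j(b-\sqrt{1-t}\,x)$. Since $q_j\le1/s$, (6) and the bound on $|u|_1$ show that, for $1\le r\le2R$,
$$\varepsilon^rM_r(f)\le\sqrt{1-t}\,(CL^6\varepsilon/s)^r\,(2/s)\le2\sqrt{1-t}\,s^{-2}.$$
The heat equation $\partial_tq_j=\frac12\langle\Sigma,\nabla^2q_j\rangle$ gives
$$\psi_j'(t)=-\frac{E[W\cdot\nabla f(W)]-\langle\Sigma,E\nabla^2f(W)\rangle}{2(1-t)}.$$
By (A) and (7),
$$|\psi_j'(t)|\le\frac{CL^{18}\varepsilon}{s(t+s^2)}\big(\psi_j(t)+e^{-5L}/s\big)+\frac{e^{-5L}}{s^2\sqrt{1-t}}.$$
Sum over $j$, use (5), and integrate over $t$. We obtain
$$\sup_b|\nabla\mathcal E_s(b)|_1\le CL^{39/2}\,\frac\varepsilon s\,\log(1+s^{-2})\Big(1+\frac{\rho_0}{s_0}\Big)+\frac{2e^{-4L}}{s^2}.\tag{8}$$

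*Step 3: integrating in $s$.* The heat equation and Gaussian integration by parts give
$$\frac d{ds}\mathcal E_{\sqrt2s}(b)=2E[G\cdot\nabla\mathcal E_s(b+sG)].$$
We have $\mathcal E_s(b)\to0$ as $s\to\infty$, and $E|G|_\infty\le C\sqrt L$. Also $\int_{s_0}^\infty s^{-1}\log(1+s^{-2})\,ds\le CL^2$. Therefore (8) yields
$$\sup_b|\mathcal E_{\sqrt2s_0}(b)|\le C\varepsilon L^{22}(1+\rho_0/s_0).$$

Finally, $\sqrt2s_0|G|_\infty\le Cs_0\sqrt L$ outside an event of probability $e^{-L}\le\varepsilon$. Removing this noise by Nazarov's inequality gives
$$\rho_0\le Cs_0L+C\varepsilon L^{22}(1+\rho_0/s_0).$$
For large $C_2$, the coefficient of $\rho_0$ on the right is at most $1/2$. The theorem follows. ∎

## 4. Cumulants in one direction

We first reduce Theorem 1 to two cases. Replacing $W$ by $(W,-W)$ turns rectangles into orthants and at most doubles $L$. Rescale the coordinates so that $\Sigma_{jj}=1$. In part (b), merge the summands into consecutive groups of $m$, which replaces $\delta$ by $m\delta$.

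The theorem is trivial if $\delta>1$, and unit variance forces $n\delta\ge1$. We may therefore assume $3np\le e^L$ and $e^{-L}\le\delta\le1$, and that one of the following holds.

* **Case G.** There is a dependency graph with degrees less than $D$. Put $\eta=0$.
* **Case M.** We have $\alpha(2)\le\eta:=e^{-C_0L^2}$. Give $[n]$ the path graph and put $D=3$.

Call a quantity *negligible* if it is at most $e^{CL^2}\eta$ in absolute value, with $C$ independent of $C_0$. The constant $C_0$ is chosen last.

**Lemma 6.** In Case M, condition (B) holds for $\varepsilon\ge CL^2\delta$.

*Proof.* Fix $u\ne0$. Put $\zeta_i=u\cdot X_i/(\delta|u|_1)$, so that $|\zeta_i|\le1$. Let $\sigma^2=\operatorname{Var}\sum_i\zeta_i$.

*Regrouping.* Scan from left to right, and close a block as soon as its sum has standard deviation at least $3$. Let $Y_1,\dots,Y_N$ be the block sums; the last block may be incomplete. Only one adjacent pair of indices straddles each boundary, so
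$$\sigma^2\ge9(N-1)-2(N-1)-4n^2\eta.$$
Thus $N\le2(1+\sigma^2)$: the number of summands now matches the variance.

*Moments of a block.* Every initial segment of a block has a sum with standard deviation less than $4$. The sum over any subinterval therefore has standard deviation less than $8$. It exceeds $16$ in absolute value with probability at most $1/4$.

Let $\beta(x)$ be the maximum, over subintervals of the block, of the probability that some initial partial sum exceeds $x$ in absolute value. For a given subinterval, let $\tau$ be the first time that its partial sum exceeds $33$ in absolute value.

If $\tau=j$ and the sum from $j+2$ onward is at most $16$ in absolute value, then the total exceeds $16$ in absolute value. Applying the mixing bound for each $j$ gives
$$\tfrac34P(\tau<\infty)-n\eta\le\tfrac14,$$
so $P(\tau<\infty)\le1/2$.

The partial sums up to time $\tau+1$ are at most $35$ in absolute value. The same decomposition therefore gives $\beta(x+35)\le\beta(x)/2+n\eta$. Hence $\beta(35k)\le2^{-k}+2n\eta$. Since $|Y_b|\le n$, we conclude that $E|Y_b|^r\le(Cr)^r$ for $r\le R$.

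*Cumulants.* Expand $\kappa_r(\sum_bY_b)$ into joint cumulants $\kappa(Y_{b_1},\dots,Y_{b_r})$. Each is a combination of products of moments, with coefficients of total absolute value at most $r^r$.

If $\{b_1,\dots,b_r\}$ is not an interval, factor every moment across a missing block. The error is negligible, and the resulting cumulant is zero. There are at most $n^r$ such tuples, so their total contribution is negligible.

At most $Nr^r$ tuples remain. By Hölder's inequality, each contributes at most $r^r(Cr)^r$. For $3\le r\le R$, it follows that
$$\frac{|\kappa_r(\sum_i\zeta_i)|}{(r-1)!}\le(1+\sigma^2)(Cr^2)^r\le(1+\sigma^2)(C'L^2)^{r-2}.$$
Multiplying by $(\delta|u|_1)^r$ gives (B). ∎

For graphs we use a quantitative form of Marcinkiewicz's theorem. The proof follows ideas of Michelen and Sahasrabudhe [16] and Eremenko and Fryntov [10].

**Lemma 7.** In Case G, condition (B) holds for $\varepsilon\ge CLD\delta$.

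*Proof.* We use a bound of Féray, Méliot and Nikeghbali [12, Chapter 9]. A sum of $n$ variables bounded by $A$, having a dependency graph with degrees less than $D$, satisfies
$$|\kappa_r|\le2^{r-1}r^{r-2}nD^{r-1}A^r.$$

Let $\zeta=u\cdot W/(2eD\delta|u|_1)$. Then $|\kappa_r(\zeta)|/r!\le n$. So $K(z)=\log Ee^{z\zeta}$ is analytic in the unit disc, and $|K'|\le4n$ on $|z|\le1/2$.

Fix $0<h\le1/8$. On the rectangle $|x|\le1/4$, $0\le y\le h$, consider the harmonic function
$$\operatorname{Re}K(x+iy)-\operatorname{Re}K(x+i(2h-y))+16nh\,\frac{\cosh(x/h)}{\cosh(1/(4h))}\,\sin\frac{h-y}h.$$
It vanishes on the top side. It is nonnegative on the bottom side, because $|Ee^{(x+2ih)\zeta}|\le Ee^{x\zeta}$. On the vertical sides, the difference of the first two terms is at least $-8n(h-y)$, and the last term is at least $8n(h-y)$.

By the minimum principle, the function is nonnegative on the rectangle. Divide by $h-y$ and let $y\uparrow h$. This gives
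$$\operatorname{Im}K'(x+ih)\ge-16ne^{-1/(8h)}\qquad(|x|\le1/8).$$

Put $\gamma_r=\kappa_r(\zeta)/(r-1)!$ and $h_0=1/(CL)$, with $C$ large. Then for $0\le\vartheta\le\pi$,
$$g(\vartheta):=h_0+\operatorname{Im}K'(h_0e^{i\vartheta})=h_0+\sum_{r\ge2}\gamma_rh_0^{r-1}\sin((r-1)\vartheta)\ge0.$$
Since $|\sin k\vartheta|\le k\sin\vartheta$ on $[0,\pi]$, we have
$$\Big|\int_0^\pi g(\vartheta)\sin k\vartheta\,d\vartheta\Big|\le k\int_0^\pi g(\vartheta)\sin\vartheta\,d\vartheta.$$
Taking $k=r-1$ gives $|\gamma_r|\le2rh_0^{-(r-2)}(\gamma_2+1)$. Rescaling gives (B). ∎

## 5. The cumulant expansion

In this section, all functions are evaluated in the cube $[-n\delta,n\delta]^p$. We take the suprema $M_r(f)$ over that cube, which only strengthens (A). Put $M_*(f)=\max_{1\le r\le2R}M_r(f)$. For $A\subset[n]$, let $N(A)$ consist of $A$ and its neighbours.

Strong mixing separates a past from a future. It does not directly separate an interval from both of its sides at once. The next lemma shows that it does so for smooth functions of the sum.

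**Lemma 8.** Let $A$ be connected and $1\le r\le R$. Let $Y$ be a centered random $r$-tensor that is a function of $(X_i)_{i\in A}$, with $|Y|_\infty\le1$. Then
$$\Big|E\Big\langle Y,\nabla^rf\Big(\sum_{i\notin N(A)}X_i\Big)\Big\rangle\Big|\le n(C\delta)^RM_{R+r}(f)+e^{CL^2}\eta M_*(f).$$

*Proof.* In Case G the left side is zero. Consider Case M and put $g=\nabla^rf$. Write $\approx$ for equality up to an error of
$$(C\delta)^RM_{R+r}(f)+e^{CL^2}\eta M_*(f).$$

*Short sums decouple.* Let $V,V'$ be sums of $X_i$'s lying strictly on opposite sides of some index, where $V$ has at most $R$ terms. Let $Y'$ depend on only one of the two sides, with $|Y'|_\infty\le1$, and fix $x$. We claim that making the two sides independent preserves $E\langle Y',g(x+V+V')\rangle$ up to $\approx$.

To see this, Taylor-expand in $V$ through degree $R-1$. The remainder is at most $(R\delta)^RM_{R+r}(f)/R!$. The polynomial part consists of at most $Rp^{2R}$ products of a function of one side and a function of the other. The covariance inequality applies to each product, which proves the claim.

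*Moving a cut.* Let $A=[a_1,a_2]$, $k=a_2+1$ and $U=\sum_{i<a_1-1}X_i$. Set $X_i=0$ for $i>n$. Let $t_i$ be the operator of translation by $X_i$, and put $y_i=t_i-1$. These operators commute.

Define deterministic functionals and operators by
$$\mathcal L_a\phi=E\Big\langle Y,\phi\Big(U+\sum_{k<i<a}X_i\Big)\Big\rangle,\qquad w_{ab}=E\prod_{a<i<b}y_i,\qquad \mathcal R_b=E\prod_{i>b}t_i.$$
The quantity to be bounded is $\mathcal L_{n+1}g$. Expanding $t_i=1+y_i$ successively away from $j$ gives
$$\prod_{i>j}t_i=\sum_{b=j+1}^{j+R}\ \prod_{j<i<b}y_i\prod_{i>b}t_i+\text{remainder},$$
$$\prod_{k<i<j}t_i=\sum_{a=\max(k,j-R)}^{j-1}\ \prod_{k<i<a}t_i\prod_{a<i<j}y_i+\text{remainder}\qquad(j>k).$$

Each remainder is either zero or a translation times $R$ factors $y_i$. It therefore contributes at most $\delta^RM_{R+r}(f)$. Each displayed product of $y_i$'s is a signed sum of at most $2^R$ translations by short sums. These are separated from the other factor by the unused index $b$ or $a$. Decoupling them gives
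$$\sum_{b=j+1}^{j+R}\mathcal L_jw_{jb}\mathcal R_bg\approx\mathcal L_j\mathcal R_jg\qquad(j\ge k),\tag{9}$$
$$\sum_{a=\max(k,j-R)}^{j-1}\mathcal L_aw_{aj}\mathcal R_jg\approx\mathcal L_j\mathcal R_jg\qquad(j>k).\tag{10}$$

Now set
$$T_j=\sum_{k\le a\le j<b\le a+R}\mathcal L_aw_{ab}\mathcal R_bg.$$
The difference $T_j-T_{j-1}$ is the left side of (9) minus the left side of (10). Hence $T_j\approx T_{j-1}$.

By (9), $T_k\approx\mathcal L_k\mathcal R_kg$. Also $T_{n+1}=\mathcal L_{n+1}g$, since $y_i=0$ for $i>n$. Finally,
$$\mathcal L_k\mathcal R_kg=E\langle Y,(\mathcal R_kg)(U)\rangle\approx0$$
by the covariance inequality, because $Y$ is centered. Adding the $O(n)$ errors proves the lemma. ∎

**Lemma 9.** In both cases, condition (A) holds for $\varepsilon\ge CLD\delta$.

*Proof.* A *term of order $r$* is an expression $E\langle Y,\nabla^rf(W)\rangle$ in which $|Y|_\infty\le(2\delta)^r$ and $Y$ is a function of $(X_i)_{i\in A}$, for a connected set $A$ with $|A|\le r$. The quantity $E[W\cdot\nabla f(W)]$ is a sum of $n$ terms of order $1$.

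Given a term of order $r\le R$, put $\bar Y=Y-EY$ and $V=\sum_{i\in N(A)}X_i$. Taylor-expanding $\nabla^rf(W-V)$ around $W$ gives
$$\begin{aligned}E\langle Y,\nabla^rf(W)\rangle={}&\langle EY,E\nabla^rf(W)\rangle+E\langle\bar Y,\nabla^rf(W-V)\rangle\\&-\sum_{q=1}^{R-r}\frac{(-1)^q}{q!}E\langle\bar Y\otimes V^{\otimes q},\nabla^{r+q}f(W)\rangle+\text{remainder}.\end{aligned}$$
The remainder is at most $2(2\delta)^r(RD\delta)^{R+1-r}M_{R+1}(f)$.

Keep the first expression on the right, and bound the second by Lemma 8. On expanding $V^{\otimes q}$, the $q$-th summand becomes at most $(RD)^q$ terms of order $r+q$. Repeat the procedure on these terms.

In total, at most $n2^r(RD)^{r-1}$ terms of order $r$ arise. We obtain tensors $\tilde c_r$, which do not depend on $f$ and may be taken symmetric, such that
$$\Big|E[W\cdot\nabla f(W)]-\sum_{r=2}^R\langle\tilde c_r,E\nabla^rf(W)\rangle\Big|\le n^2R\max_{R<q\le2R}(CRD\delta)^qM_q(f)+e^{CL^2}\eta M_*(f).\tag{11}$$
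There is no contribution with $r=1$, because the $X_i$ are centered.

It remains to identify $\tilde c_r$. Take $f(x)=(u\cdot x)^q/q!$, with $|u|_1\le1$ and $2\le q\le R$. Put $\mu_k=E(u\cdot W)^k/k!$. Then (11) says that
$$q\mu_q-\sum_{r=2}^q\langle\tilde c_r,u^{\otimes r}\rangle\,\mu_{q-r}$$
is negligible. With $c_r$ in place of $\tilde c_r$, this expression is zero, by the moment–cumulant recursion.

Since $\mu_0=1$ and $|\mu_k|\le n^k$, induction on $q$ shows that $\langle\tilde c_q-c_q,u^{\otimes q}\rangle$ is negligible. The induction loses a factor of at most $(2n)^R$. By polarization, $|\tilde c_q-c_q|_\infty$ is negligible too.

Thus (11) holds with $c_r$ in place of $\tilde c_r$. Now take $\varepsilon\ge CLD\delta$ with $C$ large. Since $R\ge3L$, the first error term in (11) is at most half the bound in (A). Since $\varepsilon^{-q}\le e^{2RL}$ for $q\le2R$, the same holds for the second term when $C_0$ is large. ∎

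## 6. Proofs of the main results

**Proof of Theorem 1.** Make the reductions of Section 4. In Case G, Lemmas 7 and 9 allow $\varepsilon=CLD\delta$ in Theorem 5. In Case M, Lemmas 6 and 9 allow $\varepsilon=CL^2\delta$. These choices give (a) and (b). ∎

**Proof of Corollary 2.** We start with a perturbation bound. Suppose that $W'$ is centered and that
$$\max_j\|W_j-W_j'\|_2\le\omega\le\tfrac12,\qquad P(|W-W'|_\infty>\omega)\le2/n.$$
Then $\operatorname{Var}W_j'\ge1/4$, so Theorem 1 can be applied to $2W'$. Moreover,
$$\rho(W)\le\rho(W')+C\omega L+C/n.\tag{12}$$
To prove (12), take $(Z,Z')$ jointly Gaussian with the covariance of $(W,W')$. Then $|Z-Z'|_\infty\le C\omega\sqrt L$ outside an event of probability $1/n$, and Nazarov's inequality gives the claim. In each application below, the stated bound is trivial if $\omega>1/2$.

*Parts (i) and (ii).* Clip each $\xi_{ij}$ at $\pm CBL$ and recenter. This preserves the dependence assumptions and changes each $W_j$ by at most $Be^{-2L}$ in $L^2$. By Chebyshev's inequality, (12) applies with $\omega=Be^{-L}$. Now use Theorem 1 with $\delta=CBL/\sqrt n$. In (ii), take $m=\lceil CL^{2/\gamma}\rceil$.

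*Approximation for parts (iii) and (iv).* Put $\xi_i^{(m)}=E[\xi_i\mid U_{i-m},\dots,U_i]$ and $\xi_i^{(-1)}=0$. For fixed $k$ and $j$, the variables $\xi_{ij}^{(k)}-\xi_{ij}^{(k-1)}$ are reverse martingale differences in $i$. Their $L^q$ norms are at most $\theta_q(k)$.

We use the martingale inequality $\|\sum_i d_i\|_q^2\le(q-1)\sum_i\|d_i\|_q^2$, valid for $q\ge2$. Summing over $k$ gives, for every interval $I$,
$$\Big\|\sum_{i\in I}(\xi_{ij}-\xi_{ij}^{(m)})\Big\|_q\le\sqrt{q|I|}\,\Theta_q(m+1),\qquad\Big\|\sum_{i\in I}\xi_{ij}^{(m)}\Big\|_q\le\sqrt{q|I|}\,\Theta_q(0).\tag{13}$$

*Part (iii).* Take $m=\lceil CL^{1/\gamma}\rceil$. By (13), replacing $\xi_i$ by $\xi_i^{(m)}$ changes each $W_j$ by at most $Be^{-2L}$ in $L^2$. The new variables satisfy the same exponential moment bound, by Jensen's inequality. They have a dependency graph with $D=2m+1$. Clip them and conclude as in (i).

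*Part (iv).* Take $m=\lceil n^{1/(2a+1)}\rceil$. Group the vectors $n^{-1/2}\xi_i^{(m)}$ into consecutive blocks of length $m$. The block sums have a dependency graph with $D=3$.

Clip their coordinates at $\pm CBL^{\nu+1/2}\sqrt{m/n}$ and recenter. By (13) with $q=CL$ and Markov's inequality, (12) applies to the resulting sum with
$$\omega=CBL^{\nu+1/2}\big(m^{-a}+\sqrt{m/n}\big).$$
Both $m^{-a}$ and $\sqrt{m/n}$ are $O(n^{-a/(2a+1)})$, so Theorem 1(a) gives the result. ∎

**Further credits.** Divergence-theorem estimates on faces of polytopes were used for degenerate covariances by Fang, Koike, Liu and Zhao [11], under angle conditions that Proposition 4 does not need. Gaussian interpolation with a self-bounding inequality is standard in this subject; see [11, 15]. Partitions by accumulated variance also appear in scalar limit theory, for example in [14]. The stopping argument in Lemma 6 adapts the inequalities of Ottaviani and Hoffmann-Jørgensen. The last step of Lemma 7 is the classical coefficient bound for typically real functions. Expansions like that of Lemma 9 go back to Tikhomirov [18] and Barbour [1].
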